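\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\setlist[enumerate]{leftmargin=*,label={\upshape(\alph*)}}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\bT}{\mathbb T}\newcommand{\bA}{\mathbb A}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\fa}{\mathfrak a}
\newcommand{\ab}{\mathrm{ab}}\newcommand{\rc}{\mathrm{rc}}
\newcommand{\Nq}{\mathrm Nq}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
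\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{A note on metabelian points on curves of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of finding, on a curve of genus one over $\Q$, a point
over a soluble extension of small derived length. We prove that every such
curve with points everywhere locally has a point over a metabelian extension
of $\Q$. There is no hypothesis on the Jacobian or on the period. Without any
local hypothesis, we show that derived length $4$ suffices whenever the period
is odd or the $j$-invariant is not an integer. Both results come from a
theorem on the splitting of torsors over abelian extensions of CM fields,
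which holds at every prime $p$, whatever the image of Galois on the
$p$-torsion.
\end{abstract}
\maketitle

\section{Introduction}

A smooth projective curve $C$ of genus one over a field $k$ is a torsor under
its Jacobian $E$, and so defines a class in $H^1(k,E)$. The order of this
class is the \emph{period} of $C$. The curve has a point over an extension
$L/k$ if and only if the class restricts to $0$ in $H^1(L,E)$, and we then say
that $L$ \emph{splits} the class. Put $\Q^{(0)}=\Q$, and let $\Q^{(n+1)}$ be
the maximal abelian extension of $\Q^{(n)}$. An algebraic point on a curve
over $\Q$ is called \emph{abelian} if it is defined over $\Q^{(1)}$,
\emph{metabelian} if it is defined over $\Q^{(2)}$, and \emph{soluble} if it
is defined over some $\Q^{(n)}$.

Which curves have soluble points, and how far up this tower one must go to
find them, are long-standing questions. P\'al \cite{Pal} has shown that curves
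of genus $0$, $2$, $3$, and $4$ always have soluble points. In genus one the
first layer is not enough: Clark \cite{Clark} has constructed, for every
number field $K$, a curve of genus one over $\Q$ with no point over $K^{\ab}$.
The principal positive result is the following.

\begin{theorem}[\c Ciperiani--Wiles, \cite{CW}]\label{thm:CW}
Let $C/\Q$ be a curve of genus one that has points everywhere locally, and
whose Jacobian is semistable. Then $C$ has a soluble point.
\end{theorem}

Under further hypotheses, Kim \cite{Kim} has given another proof, with control
over the ramification of the splitting field.

If $\Gal(\Q(E[p])/\Q)$ is soluble, as it always is for $p=2$ and $p=3$, then a
class of order $p^k$ is split by a soluble extension for a simple reason: an
abelian extension of $\Q(E[p^k])$ will do. However, unless $E$ has complex
multiplication, the derived length of $\Gal(\Q(E[p^k])/\Q)$ tends to infinity
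with $k$. Our aim is to bound the derived length independently of the curve.
We show that for curves with points everywhere locally, the second layer of
the tower suffices.

\begin{theorem}\label{thm:meta}
Let $C/\Q$ be a curve of genus one that has a point over $\Q_\ell^{\ab}$ for
every prime number $\ell$. Then there is a cyclic extension $K/\Q$ of degree
$10$ such that $C$ has a point over $K^{\ab}$. In particular, every curve of
genus one over $\Q$ with points everywhere locally has a metabelian point.
\end{theorem}

Thus the single field $\Q^{(2)}$ splits the Tate--Shafarevich groups of all
elliptic curves over $\Q$. With no local hypothesis, we obtain the following.

\begin{theorem}\label{thm:four}
Let $C/\Q$ be a curve of genus one with Jacobian $E$. If $j(E)\notin\Z$, or if
the period of $C$ is odd, then $C$ has a point over $\Q^{(4)}$.
\end{theorem}

In the remaining case, of even period and integral $j$-invariant, we do not
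obtain a uniform bound. Theorem \ref{thm:four}, applied to the odd part of the
class, and the above observation for $p=2$ still give a soluble point.

We deduce Theorems \ref{thm:meta} and \ref{thm:four} from a general splitting
theorem over CM fields, Theorem \ref{thm:split}. The idea of splitting torsors
by means of Kolyvagin classes in an anticyclotomic tower is due to
\c Ciperiani and Wiles. We apply it to a twist of $E$, where it yields a
splitting result up to an exponent that is independent of the twist, and we
then remove that exponent by a divisibility argument. Section \ref{sec:CM}
collects what we need on ring class fields and CM points. In Section
\ref{sec:nonvan} we prove a variant of the non-vanishing theorems of
Cornut--Vatsal \cite{CV} and Aflalo--Nekov\'a\v r \cite{AN}. Like Cornut
\cite{Cornut} and \cite{AN}, we use a known case of the Andr\'e--Oort
conjecture. In Section \ref{sec:Kol} we study the Tate--Shafarevich group of
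the twist by Kolyvagin's method, as developed in \cite{Gross,McC,BD,Nek}. The
splitting theorem is proven in Section \ref{sec:split}, and Theorems
\ref{thm:meta} and \ref{thm:four} in Section \ref{sec:appli}.

All number fields are subfields of $\C$, and $\tau$ denotes complex
conjugation. We write $G_k$ for the absolute Galois group of a field $k$, and
$\langle\cdot,\cdot\rangle_v$ for the local Tate pairing at a place $v$. Our
reference for duality theorems is \cite[Ch.~I]{Milne}.

\section{Ring class fields and CM points}\label{sec:CM}

\begin{notation}\label{not:main}
Until the end of Section \ref{sec:split}, we fix a totally real field
$F\neq\Q$, a modular elliptic curve $E/F$, and a totally imaginary quadratic
extension $K/F$. A prime of $F$ is called \emph{split} or \emph{inert} if it
is so in $K$. We also fix a prime number $p$, and a split prime $P$ of $F$
with $F_P=\Q_p$. We write $T=T_pE$ and $W=E[p^\infty]$.
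\end{notation}

\begin{assumption}\label{ass:main}
Over the same range, we assume the following.
\begin{enumerate}
\item If $[F:\Q]$ is odd, then all primes of bad reduction of $E$ are split.
If $[F:\Q]$ is even, then $E$ has multiplicative reduction at an inert prime
$w$, and all other primes of bad reduction are split.
\item If $E$ has complex multiplication over $\C$ by a field $K_E$, then some
prime of $F$ that is inert in $FK_E$ ramifies in $K$.
\end{enumerate}
\end{assumption}

For a finite place $v$ of $F$, let $\bT_v=(K\otimes_FF_v)^\times/F_v^\times$,
and let $\bT_v^0$ be its maximal compact subgroup. If $v$ is split, then
$\bT_v\cong F_v^\times$, and otherwise $\bT_v=\bT_v^0$. Let $\bT(\bA)$ be the
restricted product of the $\bT_v$. The group $\bT(F)=K^\times/F^\times$ is
discrete and cocompact in $\bT(\bA)$, has finite torsion, and embeds into each
$\bT_v$. Class field theory identifies $\cG=\bT(\bA)/\bT(F)$ with the Galois
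group of an abelian extension $K^{\rc}/K$. The element $\tau$ acts on $\cG$ by
inversion, so every field between $K$ and $K^{\rc}$ is Galois over $F$.

\begin{notation}
Let $\Omega\subset K^{\rc}$ be the fixed field of the product of the $\bT_v$
over all non-split $v$. Let $\bT^P=\prod_{v\neq P}\bT_v^0$. The map
$\bT_P^0\to\cG/\bT^P$ has finite kernel and cokernel, so the quotient $\Gamma$
of $\cG/\bT^P$ by its finite torsion subgroup is isomorphic to $\Z_p$. Let
$K_\infty\subset\Omega$ be the corresponding $\Z_p$-extension of $K$. It is
unramified outside $P$.
\end{notation}

\begin{lemma}\label{lem:cft}
\begin{enumerate}
\item If $s\in\bT(\bA)$ satisfies $s_P=1$ and has finite order in $\cG/\bT^P$,
then $s\in\bT^P$.
\item If $v\neq P$ is split, then every completion of $\Omega$ above $v$
contains the maximal abelian pro-$p$ extension of $F_v$.
\item The torsion subgroup of $E(K^{\rc})$ is finite.
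\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $s^m\in\alpha\bT^P$ for some $m\geq1$ and $\alpha\in\bT(F)$.
Looking at $P$, we see that $\alpha=1$. The claim follows, since each
$\bT_v/\bT_v^0$ is torsion free.

(b) Looking at $P$ in the same way, we see that $\bT_v^0$ injects into
$\Gal(\Omega/K)$. In $\Gamma$, the group $\bT_v^0$ has trivial image, while by
(a) a uniformiser has non-trivial image. So the Sylow pro-$p$ subgroup of
$\Gal(F_v^{\ab}/F_v)$ injects into $\Gal(\Omega/K)$.

(c) If $v$ is inert, then $\bT_v$ is generated by units, so the residue fields
of $K^{\rc}$ above $v$ are finite. Now reduce $E$ at two inert primes of good
reduction and of different residue characteristics.
\end{proof}

\begin{lemma}\label{lem:image}
There is an integer $e\geq1$ such that the image of $\Z_p[G_\Omega]$ in
$\End T$ contains $p^e\End T$, and some element of $G_\Omega$ acts on $T$ as
the scalar $1+p^e$.
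\end{lemma}
\begin{proof}
Let $H$ and $H'$ be the images of $G_K$ and of $G_\Omega$ in $\GL(T)$. Then
$H'$ contains the commutator subgroup of $H$. Moreover, $\det H'$ is open in
$\Z_p^\times$, because $\tau$ acts on $\Gal(\Omega\cap K(\mu_{p^\infty})/K)$
both trivially and by inversion. If $E$ has no complex multiplication, then
$H$ is open in $\GL(T)$ by \cite{Serre}, and hence so is $H'$.

Otherwise, the prime in Assumption \ref{ass:main}(b) has residue degree $1$ in
$\Omega$, so $K_E\not\subset\Omega$. Thus $H$ is open in the normaliser of the
Cartan subgroup $(K_E\otimes\Q_p)^\times$, and $H'$ is not contained in the
Cartan subgroup. The commutators of $H$ generate an open subgroup of the
elements of norm $1$, so $H'$ meets the Cartan subgroup in an open subgroup.
In both cases $H'$ spans $\End T\otimes\Q_p$ and contains an open group of
scalars.
\end{proof}

We fix such an $e$. Next, we recall some standard facts on Shimura curves,
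for which see \cite[\S\S3.1--3.2]{YZZ} and \cite{Nek}. Let $B$ be the
quaternion algebra over $F$ that ramifies precisely at the real places other
than the given embedding $F\subset\R$ and, if $[F:\Q]$ is even, at $w$. Fix an
embedding of $K$ into $B$, and a point $h\in\C\setminus\R$ that is fixed by
$K^\times$. Let $G(\bA)$ be the restricted product of the groups
$B_v^\times/F_v^\times$ over the finite places. For a compact open subgroup
$U$ of $G(\bA)$, the Shimura curve $X_U$ is a smooth projective connected
curve over $F$, not necessarily geometrically connected, with
\[
X_U(\C)=B^\times\backslash(\C\setminus\R)\times G(\bA)/U.
\]
The CM points $[h,g]$ are defined over $K^{\rc}$ and are permuted by $G_F$.
With a suitable normalisation of the reciprocity map, $t\in\bT(\bA)$ sends
$[h,g]$ to $[h,tg]$.

Let $\Pi=\varinjlim_U\Hom_F(\Jac X_U,E)\otimes\Q$. Since $E$ is modular,
$\Pi\otimes\C=\bigotimes_v\Pi_v$ is the finite part of the Jacquet--Langlands
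transfer of the automorphic representation attached to $E$. By means of the
Hodge class, we view each $f\in\Pi^U$ as a rational multiple of a morphism
$X_U\to E$ over $F$.

\begin{definition}
For $f\in\Pi$, put $\mathrm{ev}(f)=f([h,1])\in E(K^{\rc})\otimes\Q$. Let $\cH$
be the image of $\mathrm{ev}$.
\end{definition}

We have $\mathrm{ev}(gf)=f([h,g])$. So $\mathrm{ev}$ is
$\bT(\bA)$-equivariant, and $\cH$ is stable under $G_F$. For a prime $q$ of
$F$ of good reduction, let $\Fr$ be the $\Nq$-power Frobenius endomorphism of
the reduction of $E$, and let $a_q$ be its trace.

\begin{lemma}\label{lem:euler}
Let $L/K$ be a finite subextension of $K^{\rc}$. Every element of $\cH$ has a
non-zero multiple that is represented by a point $z\in E(H)$, where
$L\subset H\subset K^{\rc}$ and $H/K$ is finite, such that the following hold
for all but finitely many inert primes $q$.
\begin{enumerate}
\item The prime of $K$ above $q$ splits completely in $H$. There is a cyclic
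extension $H_q/H$ of degree $\Nq+1$ inside $K^{\rc}$ that is totally ramified
at the primes above $q$, and unramified elsewhere.
\item There is a point $z_q\in E(H_q)$ such that $\Tr_{H_q/H}z_q=a_qz$, and
such that $z_q\equiv\Fr z$ modulo every prime above $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the element be $\mathrm{ev}(f)$. Choose $U=\prod U_v$ fixing $f$, put
$Z_v=\bT_v\cap U_v$, and let $H$ be the fixed field of $Z=\prod Z_v$. Take $U$
so small that $L\subset H$, and that for two different $v$ the group $Z_v$
contains no non-trivial torsion element of $\bT(F)$. Then
$\bT(F)\cap\bT_v^0Z$ is trivial for every $v$. Hence $\Gal(K^{\rc}/H)=Z$, and
the inertia subgroups above $v$ lie in $Z_v$.

For almost all inert $q$, the group $U_q$ is the stabiliser of a vertex of the
Bruhat--Tits tree, and $Z_q=\bT_q$ permutes the neighbouring vertices
transitively, through a cyclic quotient of order $\Nq+1$. This quotient
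defines $H_q$. Scale $f$ to be a morphism, and put $z=f([h,1])$ and
$z_q=f([h,g_q])$, where $g_q$ moves the vertex to a neighbour. The Hecke
operator at $q$ acts on $f$ by $a_q$, so the trace relation holds up to
torsion. By Lemma \ref{lem:cft}(c), it holds exactly after a further scaling
that is independent of $q$. The congruence is the Eichler--Shimura relation at
a CM point, see \cite[\S4]{Nek}.
\end{proof}

\section{Non-vanishing}\label{sec:nonvan}

We will use the Andr\'e--Oort conjecture for powers of a Shimura curve, in the
following form. \emph{Let $Y$ be an irreducible subvariety of $X_{U,\C}^r$ in
which the points with all coordinates of the form $[h,g]$ are Zariski dense.
If no coordinate is constant on $Y$, and no two coordinates are related on $Y$
by a Hecke correspondence, then $Y$ is a connected component of $X_{U,\C}^r$.}
The points in question lie in one Hecke orbit, so this holds unconditionally,
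see \cite{KY} and \cite{AN}.

\begin{theorem}\label{thm:nonvan}
Let $L/K$ be a finite subextension of $\Omega$. Then all but finitely many
characters of finite order of $\Gal(LK_\infty/K)$ occur in $\cH\otimes\C$.
\end{theorem}
\begin{proof}
Every such character has the form $\chi_0\chi_1$, where $\chi_0$ is a
character of $\Gal(L/K)$ and $\chi_1$ is one of $\Gamma$. Fix $\chi_0$, and
fix $j\geq1$ such that the $p$-part of its order divides $p^j$. Identify $B_P$
with $M_2(\Q_p)$ in such a way that $\bT_P=\Q_p^\times$ consists of the
matrices $\diag(a,1)$. Put
$u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and
$\nu_n=u(p^{-n})$.

Let $\psi$ be a character of $\Z_p$ of order $p^j$, and let $n$ be large. Say
that $\chi_1$ has \emph{type} $(n,\psi)$ if
$\chi_1(\exp(p^{n-j}a))=\psi(a)$ for all $a\in\Z_p$. Almost every $\chi_1$ has
a type, and there are finitely many of each type. Any two of the same type
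have the form $\chi_1$ and $\chi_1^b$ with $b\equiv1\pmod{p^j}$, so their
products with $\chi_0$ are Galois conjugate. Since $\cH$ is a $\Q$-vector
space, it is enough to show that for fixed $\psi$ and all large $n$, some
$\chi_0\chi_1$ with $\chi_1$ of type $(n,\psi)$ occurs in $\cH\otimes\C$.

Choose a non-zero $f=\bigotimes f_v\in\Pi\otimes\C$ on which $\bT^P$ acts
through $\chi_0$, and such that $u(ap^{-j})f=\psi(a)f$ for all $a\in\Z_p$. At
the split places, including $P$, a suitable $f_v$ exists because the Kirillov
model contains all locally constant functions of compact support on
$F_v^\times$. At the other places $\chi_0$ is trivial. If $v\neq w$ is
non-split, then $\Pi_v$ is a principal series, and $\bT_v$ acts simply
transitively on $\mathbb P^1(F_v)$, so there is a fixed vector. Finally,
$\Pi_w$ is an unramified character of order at most $2$ composed with the
reduced norm, and so is trivial on $\bT_w$. For almost all $v$ we may take
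$f_v$ to be spherical. Let $U=\prod U_v$ fix $f$.

Let $t_1,\dots,t_r\in\bT(\bA)$ represent the torsion subgroup of $\cG/\bT^P$,
and put
\[
y_n=\sum_i\chi_0(t_i)^{-1}f([h,t_i\nu_n])\in\cH\otimes\C.
\]
The kernel of $\cG\to\Gamma$ acts on $y_n$ through $\chi_0$. The identity
\begin{equation}\label{eq:conj}
\nu_n^{-1}\diag(\alpha,1)\nu_n=u((\alpha-1)p^{-n})\diag(\alpha,1)
\end{equation}
shows that, for large $n$, the element $\exp(p^{n-j}a)$ of $\bT_P$ acts on
$y_n$ by $\psi(a)$. It therefore suffices to prove that $y_n\neq0$ for all
large $n$.

Let $x_n=([h,t_i\nu_n])_i\in X_U^r$. The stabiliser in $\cG$ of each
coordinate of $x_n$ is the image of $\bT(\bA)\cap\nu_nU\nu_n^{-1}$. By
\eqref{eq:conj}, the degrees of the coordinates tend to infinity with $n$.

Suppose that, for infinitely many $n$, the coordinates $i$ and $i'$ of $x_n$
are related by a fixed Hecke correspondence $UgU$. For these $n$, there are
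$\alpha_n\in\bT(F)$ such that
\[
s_n=\alpha_nt_i^{-1}t_{i'}\in\nu_nUgU\nu_n^{-1}.
\]
Away from $P$, the $s_n$ lie in a compact set, and by \eqref{eq:conj} their
components at $P$ tend to $1$. Since $\bT(F)$ is discrete, some value $s$ is
taken by infinitely many $s_n$, and it satisfies $s_P=1$. By Lemma
\ref{lem:cft}(a) we have $s\in\bT^P$, whence $i=i'$.

Now suppose that $y_n=0$ for infinitely many $n$. By the last two paragraphs
and the Andr\'e--Oort statement, the Zariski closure of the corresponding
$x_n$ contains a connected component $Y_1\times\dots\times Y_r$ of
$X_{U,\C}^r$. Write $\chi_0(t_i)^{-1}f=\sum_lc_lf_{l,i}$, where the
$c_l\in\C$ are linearly independent over $\Q$, and the $f_{l,i}\in\Pi^U$ are
morphisms. For each $l$, the morphism
$\sum_if_{l,i}\circ\mathrm{pr}_i$ maps these $x_n$ to torsion points of
$E(K^{\rc})$. By Lemma \ref{lem:cft}(c), it is constant on $\prod Y_i$, so
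$f_{l,i}$ is constant on $Y_i$. Being defined over $F$, the morphism $f_{l,i}$
is then constant on every geometric component of $X_U$, and so is $0$ in
$\Pi$. Thus $f=0$, which is a contradiction.
\end{proof}

\section{Kolyvagin classes on a twist}\label{sec:Kol}

\begin{definition}
A finite subextension $L/K$ of $\Omega$ is \emph{large} if every character of
finite order of $\Gal(LK_\infty/K)$ that does not factor through $\Gal(L/K)$
has order greater than $2$ and occurs in $\cH\otimes\C$.
\end{definition}

By Theorem \ref{thm:nonvan}, every finite subextension of $\Omega$ is
contained in a large one.

\begin{notation}\label{not:twist}
In this section, $L$ is large, and $m$ is a positive integer. Let $L_m$ be the
extension of $L$ of degree $p^m$ in $LK_\infty$, and let $\gamma$ generate
$\Gal(L_m/L)$. Let $I$ be the ideal of $\Z[\Gal(L_m/K)]$ generated by
$\gamma-1$, and let $R$ be the quotient of the group ring by the annihilator
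of $I$. Then $I$ is free of rank $1$ over $R$. The group $G_F$ acts on $I$,
with $G_K$ acting by multiplication, and $\tau$ by inverting group elements.

Let $A=E\otimes I$ be the corresponding twist of a power of $E$, see
\cite{MRS}. This is an abelian variety over $F$, with
$A(\bar F)=E(\bar F)\otimes I$ and with dual $A^\vee=E\otimes I^*$, where
$I^*=\Hom(I,\Z)$. Over $K$, the ring $R$ acts on $A$ and $A^\vee$ through the
actions of $\Gal(L_m/K)$ on $I$ and $I^*$, and we have
\[
A=\Res_{L/K}A_0,\qquad A_0=\ker(\Tr\colon\Res_{L_m/L}E\to E).
\]
Finally, put $R_p=R\otimes\Z_p$ and $M=L_m(E[p^\infty])$.
\end{notation}

Lemma \ref{lem:image} has two consequences, in which the exponent depends on
neither $L$ nor $m$.
\begin{enumerate}[label=(I\arabic*)]
\item The image of $\Z_p[G_K]$ in $\End T\otimes R$ contains
$p^e\End T\otimes R$. Indeed, it contains $p^e\End T\otimes1$, and we may
multiply by elements of $G_K$.
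\item The groups $H^1(M/K,T_pA)$ and $H^1(M/K,A^\vee[p^\infty])$ are killed by
$p^e$. Indeed, a central element of $\Gal(M/K)$ acts on both modules as
$1+p^e$.
\end{enumerate}

Let $\lambda\nmid p$ be a prime of $K$ at which $A$ has good reduction
$\tilde A$, and let $I_\lambda$ be its inertia group. Recall that restriction
and reduction embed $H^1(K_\lambda,A)[p^\infty]$ into
$\Hom(I_\lambda,\tilde A[p^\infty])$. We fix an element
$s_\lambda\in I_\lambda$ that generates the maximal pro-$p$ quotient. A class
$d$ is then determined by the point $d(s_\lambda)$.

\begin{lemma}\label{lem:classes}
Let $\eta\in\{\pm1\}$. There is a point $y\in A(K)$ with trivial annihilator
in $R$, with $\tau y=\eta y$, and with the following property. For all but
finitely many inert primes $q$, and for all $N$ such that $p^N$ divides $a_q$
and $\Nq+1$, there is a class $d\in H^1(K,A)[p^N]$ such that:
\begin{enumerate}
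\item $d$ is split by $K^{\ab}$;
\item $d$ is locally trivial away from the prime $\lambda$ of $K$ above $q$;
\item $d(s_\lambda)=-\Fr(\Fr^2-1)\tilde y_N$, where $\Fr$ acts on
$\tilde A=\tilde E\otimes I$ through the first factor, and $p^N\tilde y_N$ is
the reduction of $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $L$ is large, $R\otimes\Q$ is a product of CM fields, and the subspace
$(\cH\otimes I)^{G_K}$ of $A(K)\otimes\Q$ is a faithful module over it. The
action of $\tau$ on this module is semilinear for complex conjugation, so each
isotypic component contains non-zero eigenvectors of both signs. Hence the
module contains an element with trivial annihilator and with sign $\eta$. We
will take $y$ to be a multiple of it.

The points with the last property in the lemma form a group. The module is
spanned by the elements $\Tr_{H/K}(z\otimes i)$, with $i\in I$, and with $z$
and $H\supset L_m$ as in Lemma \ref{lem:euler}. So it suffices to establish
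that property for a non-zero multiple of $y_0=\Tr_{H/K}(z\otimes i)$.

Let $H'/H$ be the subextension of $H_q$ of degree $p^N$. Its Galois group is
generated by the image $\sigma$ of $s_\lambda$. The point
\[
z'=\Tr_{H_q/H'}z_q-p^{-N}a_qz
\]
has trace $0$ to $H$, so $\sigma\mapsto z'$ defines a class
$d_H\in H^1(H'/H,E(H'))$. This class is unramified away from $q$. So if $c$ is
the product of the Tamagawa numbers of $E/H$, then $cd_H$ is locally trivial
away from $q$, by \cite[Proposition I.3.8]{Milne}. Let $d\in H^1(K,A)$ be the
corestriction of $cd_H\otimes i$. It satisfies (b). Since $H'/K$ is abelian,
the restriction of $d$ to $H$ is given by
\[
\sigma\mapsto c\sum_g g(z'\otimes i),
\]
where $g$ runs over representatives of $G_K/G_H$. This proves (a).

Modulo every prime above $q$, the point $z'$ is congruent to the image of $z$
under the endomorphism $p^{-N}((\Nq+1)\Fr-a_q)$. Since $\lambda$ splits
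completely in $H$, it follows that
$d(s_\lambda)=((\Nq+1)\Fr-a_q)\tilde y_N$, where $p^N\tilde y_N$ is the
reduction of $cy_0$. The relation $\Fr^2-a_q\Fr+\Nq=0$ gives
\[
(\Nq+1)\Fr-a_q=(a_q-\Fr)(\Fr^2-1).
\]
The point $(\Fr^2-1)\tilde y_N$ is killed by $p^N$, and hence by $a_q$. So (c)
holds for $cy_0$.
\end{proof}

\begin{lemma}\label{lem:kummer}
Let $y\in A(K)$ have trivial annihilator in $R$, and let
$\kappa\colon G_M\to T_pA$ be its Kummer homomorphism.
\begin{enumerate}
\item The image of $\kappa$ has finite index in $T_pA$.
\item If the restriction to $G_M$ of a class in $H^1(K,A^\vee[p^\infty])$
vanishes on $\ker\kappa$, then the image of that class in $H^1(K,A^\vee)$ is
killed by $p^{3e}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\fa\subset I\otimes\Z_p$ be the $R_p$-submodule generated by the
coordinates of the elements of $\kappa(G_M)$ with respect to a basis of $T$.
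By (I1), we have
\[
p^e(T\otimes\fa)\subset\kappa(G_M)\subset T\otimes\fa.
\]
If $\fa$ had infinite index, then it would be killed by some non-zero
$r\in R_p$, because $R_p\otimes\Q$ is a product of fields. By (I2), we would
have $p^ery=0$ in $A(K)\otimes\Z_p$. This is impossible, since
$R_py\cong R_p$.

(b) The restriction of the class has the form $\psi\circ\kappa$, where
$\psi\colon\kappa(G_M)\to A^\vee[p^\infty]$ is $G_K$-equivariant. Put
$J=I^*\otimes\Q_p/\Z_p$, so that $A^\vee[p^\infty]=T\otimes J$. By (I1), the
map
\[
T\otimes\fa\to T\otimes J,\qquad x\mapsto p^e\psi(p^ex),
\]
commutes with $\End T\otimes R$. It therefore equals $1\otimes\beta$ for some
$\beta\in\Hom_{R_p}(\fa,J)$. The module $J$ is isomorphic to the Pontryagin
dual of $R_p$, and so is injective. Thus $\beta$ extends to $I\otimes\Z_p$.
Since $I$ is free, the extension has the form $\alpha\otimes p^{-j}$ with
$\alpha\in\Hom_R(I,I^*)$. View $\alpha$ as a homomorphism $A\to A^\vee$ over
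$K$. Then $p^{2e}$ times our class agrees on $G_M$ with the Kummer class of
$\alpha(y)\otimes p^{-j}\in A^\vee(K)\otimes\Q_p/\Z_p$. The claim follows from
(I2).
\end{proof}

Recall that the kernels of the Cassels--Tate pairing between
$\Sha(A/K)[p^\infty]$ and $\Sha(A^\vee/K)[p^\infty]$ are the maximal divisible
subgroups. We will use the following standard formula for it, see
\cite[\S I.6]{Milne} and \cite{McC}. Let $d\in H^1(K,A)$ be such that
$p^bd\in\Sha(A/K)$, and let $\xi_v\in H^1(K_v,A[p^b])$ lift its localisations.
If $\tilde t\in H^1(K,A^\vee[p^b])$ lifts $t\in\Sha(A^\vee/K)$, then
\begin{equation}\label{eq:CT}
\langle p^bd,t\rangle=\pm\sum_v\langle\xi_v,\tilde t_v\rangle_v.
\end{equation}

\begin{theorem}\label{thm:sha}
In the situation of Notation \ref{not:twist}, every element of
$8p^{5e}\Sha(A/K)[p^\infty]$ is split by $K^{\ab}$.
\end{theorem}
\begin{proof}
Let $D$ be the group of those elements of $\Sha(A/K)[p^\infty]$ that are split
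by $K^{\ab}$, and let $D^\perp\subset\Sha(A^\vee/K)[p^\infty]$ be its
orthogonal complement. It suffices to show that $8p^{5e}$ kills $D^\perp$.
Indeed, $\Sha(A^\vee/K)[p^\infty]$ then has no non-trivial divisible subgroup,
and so is finite. The same then holds for the isogenous variety $A$, and
$\Sha(A/K)[p^\infty]/D$ is dual to $D^\perp$.

Both $D$ and $D^\perp$ are stable under $\tau$. Since $2=(1+\tau)+(1-\tau)$,
it suffices to prove that $4p^{5e}t=0$ for every $t\in D^\perp$ that has a
lift $\tilde t\in H^1(K,A^\vee[p^b])$ with
$\tau\tilde t=\epsilon\tilde t$, where $\epsilon\in\{\pm1\}$. Let
$\phi\colon G_M\to A^\vee[p^b]$ be the restriction of $\tilde t$. Take $y$ as
in Lemma \ref{lem:classes} with $\eta=-\epsilon$, and let $\kappa$ be its
Kummer homomorphism. For $g\in G_M$, we have
\begin{equation}\label{eq:square}
\kappa((\tau g)^2)=(1-\epsilon\tau)\kappa(g),\qquad
\phi((\tau g)^2)=(1+\epsilon\tau)\phi(g).
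\end{equation}
The subgroup $Y=\phi(\ker\kappa)$ of $A^\vee[p^b]$ is stable under $G_F$. Let
$\theta$ be the automorphism $\tau\otimes1$ of $T_pA=T\otimes I$, which
commutes with $\tau$. Write $(\cdot,\cdot)$ for the Weil pairing
$T_pA\times A^\vee[p^b]\to\mu_{p^b}$. We claim that
\begin{equation}\label{eq:claim}
\bigl(\theta(1-\epsilon\tau)x,(1+\epsilon\tau)x'\bigr)=1
\quad\text{for all }x\in T_pA\text{ and }x'\in Y.
\end{equation}

Choose $g_0\in\ker\kappa$ with $\phi(g_0)=x'$. By Lemma \ref{lem:kummer}(a),
there are $a\geq0$ and $g_1\in G_M$ with $\kappa(g_1)=p^ax$. Put $N=a+2b$ and
$g=g_0g_1^{p^b}$, so that
\[
\kappa(g)=p^{N-b}x,\qquad\phi(g)=x'.
\]
The extension of $L_m(E[p^N])$ that is cut out by $\tilde t$ and by the Kummer
class of $y$ modulo $p^N$ is Galois over $F$. By the Chebotarev density
theorem, it has infinitely many primes whose Frobenius over $F$ is $\tau g$.
Let $q$ be the prime of $F$ below one of them, chosen outside all the finite
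exceptional sets. Then $q$ is inert, and $p^N$ divides $a_q$ and $\Nq+1$. Let
$\lambda$ and $d$ be as in Lemma \ref{lem:classes}.

Reduction at the chosen prime identifies $\theta$ on $A[p^N]$ with $\Fr$ on
$\tilde A[p^N]$, and the Frobenius of $\lambda$ is $(\tau g)^2$. By
\eqref{eq:square} and Lemma \ref{lem:classes}(c), the point $d(s_\lambda)$
lies in $A[p^b]$, and is the image of $-\theta(1-\epsilon\tau)x$ under
$T_pA\to A[p^b]$. In particular $p^bd\in D$, so that
$\langle p^bd,t\rangle=0$. Only $\lambda$ contributes to \eqref{eq:CT}. The
group $G_{K_\lambda}$ acts trivially on $A[p^b]$ and on $A^\vee[p^b]$. The
homomorphism $\xi_\lambda$ maps $s_\lambda$ to $d(s_\lambda)$, while
$\tilde t_\lambda$ is unramified and maps Frobenius to $(1+\epsilon\tau)x'$.
The local pairing of two such classes vanishes if and only if the Weil pairing
of these two values is trivial. This proves \eqref{eq:claim}.

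The adjoint of $\tau$ for the Weil pairing is $-\tau$, so \eqref{eq:claim}
says that $(1+\epsilon\tau)^2=2(1+\epsilon\tau)$ kills $Y$. Thus $\tau$ acts
on $2Y$ as a scalar. By (I1), the group $2Y$ is stable under $p^e\End T$. Its
annihilator in $\End T$ is therefore a left ideal that is stable under right
multiplication by $p^e\End T$, and that contains
$p^e(\tau\alpha\tau-\alpha)$ for every $\alpha\in\End T$. On $T$, the
involution $\tau$ has determinant $-1$, so it is not a scalar modulo $2p$.
Hence the two-sided ideal generated by all $\tau\alpha\tau-\alpha$ contains
$2$. It follows that $4p^{2e}Y=0$. Lemma \ref{lem:kummer}(b), applied to
$4p^{2e}\tilde t$, now gives $4p^{5e}t=0$.
\end{proof}

\section{The splitting theorem}\label{sec:split}

In this section we remove the exponent from Theorem \ref{thm:sha}, and return
from $A$ to $E$. The first lemma holds for any elliptic curve $E$ over any
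number field $L$.

\begin{lemma}\label{lem:approx}
Let $S$ be a finite set of places of $L$ that contains the infinite places,
those above $p$, and those of bad reduction. Let $b_v\in H^1(L_v,E[p^k])$, for
$v\in S$, be such that $\sum_{v\in S}\langle b_v,y_v\rangle_v=0$ for every
class $y$ that is inflated from $\Gal(L(E[p^k])/L)$. Then there is a class
$b\in H^1(L,E[p^k])$ with these localisations, such that every prime
$v\notin S$ at which $b$ ramifies has local degree $1$ over $\Q$ and splits
completely in $L(E[p^k])$.
\end{lemma}
\begin{proof}
Only finitely many classes $y\in H^1(L,E[p^k])$ are unramified outside $S$. If
such a $y$ is not inflated, then it restricts to a non-zero homomorphism over
$L(E[p^k])$. By the Chebotarev density theorem, it is then non-zero at some
prime $v\notin S$ of the stated kind. Let $Q$ consist of one such prime for
each such $y$. Then $(b_v)$ is orthogonal to all classes that are unramified
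outside $S$ and vanish on $Q$. By Poitou--Tate duality, it comes from a global
class that is unramified outside $S\cup Q$.
\end{proof}

\begin{definition}
Let $L/K$ be a finite subextension of $\Omega$. For a place $v$ of $L$, let
$\cL_v\subset H^1(L_v,W)$ be $0$ if $v\mid P$, and let it be the image of
$E(L_v)\otimes\Q_p/\Z_p$ otherwise. A class in $H^1(L,W)$ is \emph{admissible}
if it lies in $\cL_v$ at every $v$.
\end{definition}

The groups $\cL_v$ are divisible, and admissibility is preserved by
restriction.

\begin{lemma}\label{lem:div}
Let $c\in H^1(L,W)$ be admissible. Then over some finite extension of $L$ in
$\Omega$, the class $c$ is $p$ times an admissible class.
\end{lemma}
\begin{proof}
Enlarging $L$, we may assume that $L(E[p])\cap LK_\infty=L$. An everywhere
locally trivial class in $H^1(L,E[p])$ is inflated from $\Gal(L(E[p])/L)$, and
vanishes on all its cyclic subgroups. A Sylow $p$-subgroup is cyclic, so the
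class is $0$. By duality, $H^2(L,E[p])$ also has no non-zero class that is
everywhere locally trivial. Since $c$ is divisible by $p$ everywhere locally,
it follows that $c=pc_1$ for some $c_1\in H^1(L,W)$.

Let $S$ be as in Lemma \ref{lem:approx}, and such that $c_1$ is unramified
outside $S$. For $v\in S$, choose $b_v\in H^1(L_v,E[p])$ whose image in
$H^1(L_v,W)$ is congruent to $c_1$ modulo $\cL_v$. Let $L_1$ be the extension
of $L$ of degree $p$ in $LK_\infty$. Every class $y$ that is inflated from
$\Gal(L_1(E[p])/L_1)$ is the restriction of some $y_0\in H^1(L,E[p])$. The sum
of its pairings with the restrictions of the $b_v$ is therefore
$p\sum_{v\in S}\langle b_v,y_{0,v}\rangle_v=0$. Let $b\in H^1(L_1,E[p])$ be
given by Lemma \ref{lem:approx}, and put $c'=c_1-b\in H^1(L_1,W)$.

Then $pc'=c$, and $c'$ lies in $\cL_v$ at the places above $S$. At all other
places, an unramified class with values in $W$ is $0$. It remains to consider
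the finitely many of these places at which $b$ ramifies. They have local
degree $1$ over $\Q$, and so lie above split primes of $F$. At each of them
$b$ is a homomorphism to $E[p]$. By Lemma \ref{lem:cft}(b), these
homomorphisms all vanish over a finite extension of $L_1$ in $\Omega$, and
there $c'$ is admissible.
\end{proof}

\begin{theorem}\label{thm:split}
Keep Notation \ref{not:main} and Assumption \ref{ass:main}. Let
$c\in H^1(F,W)$ vanish at $P$. Suppose that, for every finite place $v$ of
$F$, the image of $c$ in $H^1(F_v,E)$ is split by $F_v^{\ab}$, and is $0$ if
$v$ does not split in $K$. Then the image of $c$ in $H^1(F,E)$ is split by
$K^{\ab}$.
\end{theorem}
\begin{proof}
The image of $c$ in $H^1(F_v,E)$ is $0$ for almost all $v$. At the other $v$
it is split by an abelian $p$-extension, since its order is a power of $p$. By
Lemma \ref{lem:cft}(b), the class $c$ becomes admissible over a finite
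subextension of $\Omega$. By repeated use of Lemma \ref{lem:div}, there are a
large $L$ and an admissible $c'\in H^1(L,W)$ such that $c=8p^{5e}c'$ over $L$.

Lift $c'$ to $H^1(L,E[p^k])$ for some $k$. At each place $v$, the lift is the
Kummer class of a point $x_v\in E(L_v)$. For $v\mid P$ we may take $x_v$ to
have $p$-power order. Choose $m>k$ such that $p^{m-k}$ kills these points, as
well as the $p$-parts of all component groups of $E/L$. The image $c'_m$ of
the lift in $H^1(L,E[p^m])$ is locally the Kummer class of $p^{m-k}x_v$. Now
adopt Notation \ref{not:twist}.

The composition of $E\to\Res_{L_m/L}E$ with the trace is multiplication by
$p^m$. So $E[p^m]\subset A_0$, and $c'_m$ defines a class
\[
c'_A\in H^1(L,A_0)=H^1(K,A).
\]
Its localisation at a place $v$ of $L$ is the image of $p^{m-k}x_v$ under the
connecting map of $0\to A_0\to\Res_{L_m/L}E\to E\to0$. If $v\mid P$, then this
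point is $0$. At the other finite places $L_m/L$ is unramified, so the
cokernel of the local trace is a quotient of the $p$-part of the component
group, and $p^{m-k}x_v$ is a trace. Hence $c'_A\in\Sha(A/K)[p^\infty]$.

By Theorem \ref{thm:sha}, the class $8p^{5e}c'_A$ is split by $K^{\ab}$. Its
image in $H^1(K,\Res_{L_m/K}E)=H^1(L_m,E)$ is the image of $c$. The last
identification is given by restriction to $L_m$ followed by the projection
onto $E$. Since $L_m\subset K^{\ab}$, the theorem follows.
\end{proof}

\section{Applications}\label{sec:appli}

We now prove Theorems \ref{thm:meta} and \ref{thm:four}. Let $C/\Q$ be a curve
of genus one with Jacobian $E$. By \cite{BCDT} and soluble base change and
descent \cite[Lemma 2.2.2]{BLGGT}, the curve $E$ is modular over every totally
real field whose Galois closure is soluble over $\Q$.

\begin{notation}
For each prime number $p$ dividing the period, lift the $p$-primary component
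of the class of $C$ to a class in $H^1(\Q,E[p^k])$, for some $k$. Let $S$ be a
finite set of places of $\Q$ that contains $\infty$, these primes $p$, the
primes of bad reduction, and those at which one of the lifts ramifies. Let
$r\notin S$ be a prime number that splits completely in
$\Q(\mu_5,\ell^{1/5}:\ell\in S\setminus\{\infty\})$, and let $F_1$ be the
quintic subfield of $\Q(\mu_r)$. All places in $S$ split completely in $F_1$.
\end{notation}

Theorem \ref{thm:split} requires a prime of degree one at which the class
vanishes. The purpose of $F_1$ is to provide one.

\begin{lemma}\label{lem:decomp}
Let $c\in H^1(\Q,E[p^k])$ be one of the lifts. Over $F_1$ we have $c=c_1+c_2$,
where each $c_i\in H^1(F_1,E[p^k])$ has the following properties.
\begin{enumerate}
\item Above each place in $S$, the class $c_i$ vanishes at two or more places,
and equals $c$ at the others.
\item At each place $v$ not above $S$, its image in $H^1(F_{1,v},E)$ is split
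by an abelian extension.
\end{enumerate}
\end{lemma}
\begin{proof}
Above each place in $S$, put $b_v=c_v$ at two places of $F_1$, and $b_v=0$ at
the other three. The field $F_1$ is totally ramified at $r$, and so is
linearly disjoint from $\Q(E[p^k])$. Thus every class $y$ that is inflated
from $\Gal(F_1(E[p^k])/F_1)$ is the restriction of a class $y_0$ over $\Q$
that is unramified outside $S$. By the reciprocity law,
\[
\sum_v\langle b_v,y_v\rangle_v
=2\sum_{\ell\in S}\langle c_\ell,y_{0,\ell}\rangle_\ell=0.
\]
Let $c_1$ be given by Lemma \ref{lem:approx}, and put $c_2=c-c_1$. Then (a)
holds. Away from $S$, each $c_i$ is locally either unramified or a
homomorphism, which gives (b).
\end{proof}

We refer to the finitely many classes $c_i$ so obtained, as $p$ varies, as the
\emph{pieces} of $C$. If a field containing $F_1$ splits the images of all the
pieces in $H^1(F_1,E)$, then $C$ has a point over that field.

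\begin{proof}[Proof of Theorem \ref{thm:meta}]
The primary components of the class of $C$ are multiples of that class. So by
the hypothesis and Lemma \ref{lem:decomp}, the image of each piece in
$H^1(F_{1,v},E)$ is split by $F_{1,v}^{\ab}$, for every finite place $v$.

Choose an imaginary quadratic field $K_0$ in which all primes in $S$ split,
as do all primes below a place at which some piece ramifies. If $E$ has
complex multiplication by $K_E$, then also require $K_0$ to ramify at a
further prime number that is inert in $K_E$ and unramified in $F_1$. Put
$F=F_1$ and $K=F_1K_0$. Then $K/\Q$ is cyclic of degree $10$, and since
$[F:\Q]$ is odd, Assumption \ref{ass:main} holds. For each piece, choose a
prime $P$ above the corresponding $p$ at which it vanishes. By Theorem
\ref{thm:split}, its image in $H^1(F,E)$ is split by $K^{\ab}$.
\end{proof}

For Theorem \ref{thm:four}, we need one local fact.

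\begin{lemma}\label{lem:local}
Let $k$ be a finite extension of $\Q_\ell$. For every class in
$H^1(k,E)[p^\infty]$, there is a finite abelian extension $k'/k$ such that the
class is split by an abelian extension of $k'$.
\end{lemma}
\begin{proof}
It suffices to split the class over an abelian extension of $k^{\ab}$. If
$\ell\neq p$, then adjoin to $k^{\ab}$ all $p$-power roots of a uniformiser of
$k$. The absolute Galois group of the resulting field has order coprime to
$p$, so the class splits there.

Suppose that $\ell=p$. Let $W^0\subset E[p^\infty]$ be the torsion of the
formal group of $E$ over a field of semistable reduction. It is stable under
$G_k$, and $E[p^\infty]/W^0$ is divisible of corank at most $1$. So
$G_{k^{\ab}}$ acts trivially on this quotient. A lift of the class to
$H^1(k,E[p^\infty])$ therefore comes from $H^1(k'',W^0)$ over some abelian
extension $k''$ of $k^{\ab}$. The field $k''$ contains $\mu_{p^\infty}$, and
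so is deeply ramified. By a theorem of Coates and Greenberg
\cite[Proposition 4.3]{CG}, the image of $H^1(k'',W^0)$ in
$H^1(k'',E[p^\infty])$ is then the image of the Kummer map. So $k''$ splits
the class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Let $c$ be a piece of $C$, belonging to the prime $p$, and let $\bar c$ be its
image in $H^1(F_1,E)$. Let $P_1\mid p$ be a place of $F_1$ at which $c$
vanishes. Recall that local characters of finite order at finitely many places
of a number field are always the components of a global character of finite
order \cite[Ch.~X]{AT}. So by Lemma \ref{lem:local}, there is a totally real
finite abelian extension $F_2/F_1$, in which $P_1$ splits completely, such
that $\bar c$ is split by $F_{2,v}^{\ab}$ for every finite place $v$. We have
$F_2\subset\Q^{(2)}$.

Suppose first that $j(E)$ is not integral at a prime $\ell$. By Lemma
\ref{lem:decomp}(a), the class $c$ vanishes at a place $w_1\neq P_1$ above
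$\ell$. By prescribing further local characters, we may arrange that
$[F_2:\Q]$ is even, and that $E$ has multiplicative reduction at a place
$w\mid w_1$ of $F_2$. Put $F=F_2$, and let $P$ be a place of $F$ above $P_1$.
Choose a totally imaginary quadratic extension $K/F$ that is inert at $w$, and
is split at $P$, at the other primes of bad reduction, and at the finite
places where $\bar c$ is non-zero. The curve $E$ has no complex
multiplication, so Theorem \ref{thm:split} applies. Thus $\bar c$ is split by
$K^{\ab}$. Since $K\subset\Q^{(3)}$, it is split by $\Q^{(4)}$.

Now suppose that $p$ is odd. Choose a totally real finite abelian extension
$F_3/F_2$ in which all places above $P_1$ split completely, and over which
$\bar c$ is everywhere locally trivial. These properties are preserved when we
replace $F_3$ by its Galois closure over $F_1$, so assume that $F_3/F_1$ is
Galois. Let $F$ be the fixed field of a Sylow $2$-subgroup of $\Gal(F_3/F_1)$,
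and let $P$ be a place of $F$ above $P_1$. Then $[F:\Q]$ is odd, and since $p$
is odd, $\bar c$ is everywhere locally trivial over $F$.

Let $K_0$ be an imaginary quadratic field in which all primes in $S$ split. If
$E$ has complex multiplication by $K_E$, then also require $K_0$ to ramify at
a prime number that is inert in $K_E$ and unramified in $F$. Some place of $F$
above that prime has odd degree, and so is inert in $FK_E$. Hence Theorem
\ref{thm:split} applies to $K=FK_0$. Again $K\subset\Q^{(3)}$, so $\bar c$ is
split by $\Q^{(4)}$.
\end{proof}

\end{document}
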